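\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Q}{{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\so}{{\mathscr O}}
\newcommand{\sx}{{\mathscr X}}
\newcommand{\sr}{{\mathscr R}}
\newcommand{\OC}{{\mathscr O}{\mathbb C}}
\newcommand{\bdr}{{\bf B}_{\rm dR}}
\newcommand{\Ddr}{D_{\rm dR}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\eet}{\operatorname{\acute{e}t}}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}

\begin{document}
\title{On the monodromy of $p$-adic entire curves}
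\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if a normal quasi-projective variety over a $p$-adic field receives a Zariski dense rigid analytic map from the affine line, then all linear representations of its geometric fundamental group have finite image. This proves the degeneracy of entire curves, predicted in general type by the non-archimedean Green--Griffiths--Lang conjecture, for every variety whose fundamental group has an infinite linear quotient. The main difficulty comes from variations of Hodge structure that are not known to be of geometric origin. We show, by counting, that the relevant ones lie in the image of the $p$-adic Riemann--Hilbert functor, together with their Hodge filtrations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $p$ be a prime and let $C$ be a complete algebraically closed extension of $\Q_p$. An \emph{entire curve} in a variety $X$ over $C$ is a non-constant rigid analytic map $f:\A^1_C\to X^{\rm an}$. It is \emph{degenerate} if its image is not Zariski dense.

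The study of these maps was developed by Cherry. The basic results are the following.

\begin{theorem}[Cherry \cite{Che94}, Cherry--Ru \cite{CR04}]\label{old}
Let $X$ be a smooth projective variety over $C$. If $X$ is an abelian variety, or if its cotangent bundle is ample, then $X$ contains no entire curve.
\end{theorem}

In particular, entire curves are degenerate as soon as $\pi_1(X)$ has infinite abelianization. It is natural to ask what happens for non-abelian fundamental groups. Over the complex numbers, Yamanoi \cite{Yam10} proved that a projective manifold with a Zariski dense entire curve has only virtually abelian linear representations. This is the linear case of an abelianity conjecture of Campana; see \cite{CDY} for open varieties. Non-archimedean forms of the Green--Griffiths--Lang conjecture and of the abelianity conjecture were stated by Javanpeykar--Vezzani \cite[Conj.\,1.1]{JV21} and by Morrow--Rosso \cite{MR}.

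We answer the question for all linear quotients of the fundamental group:

\begin{theorem}\label{main}
Let $X$ be a normal quasi-projective variety over $C$ that contains a Zariski dense entire curve. Then, for every prime $\ell$, every continuous representation $\pi_1^{\eet}(X)\to\GL_n(\ol\Q_\ell)$ has finite image.

Equivalently, descend $X$ to a subfield of $C$ and embed this subfield in $\CC$. Then every complex linear representation of the topological fundamental group of the resulting variety has finite image.
\end{theorem}

There is no restriction on $p$, on the reduction of $X$, or on its field of definition.

Let $\rho$ be an $\ell$-adic representation of $\pi_1^{\eet}(X)$. We call $\rho$ \emph{big} if there is a closed subset $\Delta\subsetneq X$ such that $\rho$ has infinite image on the normalization of every positive-dimensional subvariety not contained in $\Delta$. We call it \emph{large} if one can take $\Delta=\emptyset$.

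\begin{corollary}\label{ggl}
Let $X$ be a normal quasi-projective variety over $C$ and let $\rho$ be as above.
\begin{enumerate}
\item If $\rho$ has infinite image, every entire curve in $X$ is degenerate.
\item If $\rho$ is big, all entire curves lie in one proper Zariski closed subset.
\item If $\rho$ is large, $X$ contains no entire curve.
\end{enumerate}
\end{corollary}

Earlier results in residue characteristic $p$ concern maps to semi-abelian varieties \cite{Che94,Mor19,Mor20}, positive cotangent bundles \cite{CR04}, or particular moduli spaces. For the last, see Sun \cite{Sun} on the moduli space of curves and Oswal--Shankar--Zhu \cite{OSZ} on Shimura varieties of abelian type. Bakker--Oswal--Shankar--Yao \cite{BOSY} treat Shimura varieties and geometric period images for large $p$, over discretely valued fields. Corollary~\ref{ggl} needs no geometric origin. For instance, it excludes entire curves from any variety with a quasi-finite period map (Corollary~\ref{vhs}).

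Many of these papers also treat maps from ${\mathbb G}_m$ or from a punctured disc, and the conjectures in \cite{JV21,MR} involve such maps. We only treat the affine line, so we do not prove these conjectures in full; see Remark~\ref{gm}.

\vskip.2cm

The proof of Theorem~\ref{main} starts as in the complex case. Harmonic maps to buildings turn unbounded representations into symmetric differentials, and these vanish on entire curves. One is left with finitely many integral variations of Hodge structure in each rank. The complex argument concludes with the negative curvature of period domains, which says nothing about a $p$-adic analytic map.

Our substitute is that the Higgs field of a de Rham $p$-adic local system is a boundary map in pro-\'etale cohomology, and so vanishes along entire curves (Proposition~\ref{vanish}). To use this, we must realize a given complex variation as the $p$-adic Riemann--Hilbert transform of an \'etale local system. The obvious candidate is its own $p$-adic completion, but that this works is a special case of a conjecture of Diao--Lan--Liu--Zhu \cite[Conj.\,1.4]{DLLZ}. We avoid the conjecture by treating all the local systems at once. We show that the functor maps our finite set injectively to itself and produces the Hodge filtration (Theorem~\ref{compare}). It is then surjective, and we never need to know which permutation it induces. Counting arguments of this kind were used for rigid local systems by Esnault--Groechenig \cite{EG20}.

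Section~\ref{prelim} collects the results we quote. Section~\ref{comparison} contains the $p$-adic Hodge theory, Section~\ref{proof} the proof of Theorem~\ref{main}, and Section~\ref{examples} the applications.

\subsubsection*{Notation and conventions}
Varieties are geometrically integral and quasi-projective. The letters $K$ and $E$ denote finite extensions of $\Q_p$. A \emph{good compactification} $(\ol X,D)$ of a smooth variety $X$ is smooth and projective, with strict normal crossings boundary $D$. A local system has \emph{(quasi-)unipotent local monodromy} if the loops around the components of $D$ act (quasi-)unipotently. This does not depend on $\ol X$ and is stable under pullback. All $p$-adic local systems come from continuous representations of the \'etale fundamental group; in particular they have lattices.

\section{Preliminaries}\label{prelim}

\subsection{Entire curves}\label{entire}
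Let $X$ be a smooth variety over $C$ with a good compactification $(\ol X,D)$. Choose a subfield $k\subset C$, finitely generated over $\Q_p$, over which $\ol X$, the components of $D$ and a point of $X$ are defined. Its algebraic closure $\ol k\subset C$ has the cardinality of the continuum. We fix an abstract isomorphism $\ol k\simeq\CC$ and regard $\CC$ as a subfield of $C$. Thus $X$ is the base change of a complex variety $X_\CC$. We write $\Gamma$ for its topological fundamental group, so that $\pi_1^{\eet}(X)=\wh\Gamma$.

\begin{lemma}\label{lift}
Every $p$-adic local system on the rigid analytic line $\A^1_C$ is constant. A Zariski dense entire curve in a variety lifts to a Zariski dense entire curve in any connected finite \'etale cover, and in any projective resolution of singularities.
\end{lemma}

\begin{proof}
Finite \'etale covers of $\A^1_C$ are algebraic by \cite{Lut93}, hence split. This gives the first claim and the lifting to covers. The base change of a resolution to $\A^1_C$ is projective and is an isomorphism outside a discrete set. Its dominant component is finite and bimeromorphic over $\A^1_C$, so it defines a section. In both cases the closure of the lift has full dimension.
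\end{proof}

The next lemma is the usual application of the logarithmic derivative estimate (cf.\ \cite{CR04}).

\begin{lemma}\label{sym}
Let $f$ be a Zariski dense entire curve in $X$ and let $\omega$ be a global section of ${\rm Sym}^m\Omega^1_{\ol X}(\log D)$, $m\geq1$. Then $f^*\omega=0$.
\end{lemma}

\begin{proof}
Write $f^*\omega=g(z)\,dz^m$, with $g$ entire. Cover $\ol X$ by affine open subsets on which $\Omega^1(\log D)$ has a basis of the form $d\log u_1,\dots,d\log u_d$. By compactness, $\ol X^{\rm an}$ is covered by finitely many affinoids contained in these open subsets. On these affinoids the coefficients of $\omega$ are bounded by a constant $M$.

The Gauss point of radius $r$ maps to one of the affinoids. The functions $h_i=u_i\circ f$ are meromorphic and non-zero, so $|h_i'/h_i|_r\leq r^{-1}$. Hence $|g|_r\leq Mr^{-m}$ for all $r$, and $g=0$.
\end{proof}

Let $Z$ be a Zariski closed subset of the tangent bundle $TX_\CC$. We say that $Z$ has a \emph{first integral} if there is a non-constant rational function $g$ on $X_\CC$ such that $dg$ vanishes on $Z$ over a dense open subset of $X_\CC$.

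\begin{lemma}\label{first}
If $Z$ has a first integral and the derivative of an entire curve $f$ takes values in $Z_C$, then $f$ is degenerate.
\end{lemma}

\begin{proof}
Suppose that $f$ is Zariski dense. Then $g\circ f$ is a meromorphic function whose derivative vanishes on a non-empty open set. So it is constant, a contradiction.
\end{proof}

\subsection{Complex local systems}
Let $\sr_n$ be the set of isomorphism classes of irreducible complex local systems of rank $n$ on $X_\CC$ with unipotent local monodromy. We identify local systems with regular connections.

\begin{theorem}[Bakker--Brunebarbe--Tsimerman {\cite[Sec.\,10, Th.\,11.1]{BBT24}}]\label{kz}
Suppose that some semisimple representation $\Gamma\to\GL_n(\ol\Q)$ with unipotent local monodromy is unbounded at a finite place $v$. Then there are logarithmic symmetric differentials of positive degree on $\ol X_\CC$ whose common zero set in $TX_\CC$ has a first integral.
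\end{theorem}

Let us explain how to read this in \emph{loc.\,cit.} Take for $\Sigma$ the absolute constructible set of all semisimple local systems of rank $n$ with unipotent local monodromy. Each member of $\Sigma(\ol\Q)$ carries a $v$-adic pluriharmonic norm (see also \cite{BDDM}). The coefficients of its characteristic polynomial are logarithmic symmetric differentials, and they all vanish only if the monodromy is bounded. Their common zeros define the Katzarkov--Zuo foliation of $\Sigma$, and the cited theorem states that this foliation is algebraically integrable. Under our hypothesis it has positive codimension, so it has a first integral. For projective $X$ the result goes back to Eyssidieux \cite{Eys04}.

\begin{theorem}[Simpson \cite{Sim90,Sim92}, Mochizuki \cite{Moc06,Moc07}]\label{moc}
Fix an ample class on $\ol X_\CC$.
\begin{enumerate}
\item The set $\sr_n$ is in bijection with the set of isomorphism classes of slope stable logarithmic Higgs bundles of rank $n$ on $(\ol X_\CC,D)$ with nilpotent residues and vanishing rational Chern classes.
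\item Suppose that the Higgs bundle of $V\in\sr_n$ is fixed by the action $\theta\mapsto t\theta$ of $\CC^\times$. Then $V$ underlies a polarizable complex variation of Hodge structure.
\item If $V\in\sr_n$ underlies such a variation, its Hodge filtration $F$ extends to a filtration by subbundles of the Deligne extension $\ol V$, and the Higgs bundle of $V$ is $(\gr_F\ol V,\gr_F\nabla)$.
\end{enumerate}
\end{theorem}

In case (3) we write $\theta_V=\gr_F\nabla$. We call a local system \emph{integral} if its monodromy preserves a lattice over the integers of a number field.

\begin{lemma}\label{period}
Let $V\in\sr_n$ be integral, with infinite monodromy. Suppose that all its Galois conjugates $V^\sigma$ underlie polarizable complex variations of Hodge structure. Then the common kernel in $TX_\CC$ of the $\theta_{V^\sigma}$ has a first integral.
\end{lemma}

\begin{proof}
There is a polarized variation of $\Z$-Hodge structure whose complexification is a sum of copies of the $V^\sigma$, with shifted filtrations. This is the linear algebra in the proof of \cite[Th.\,5]{Sim92}, which does not use properness. The derivative of its period map vanishes on the common kernel. The period map is not constant: otherwise the monodromy would preserve both a lattice and a positive definite form. By \cite[Th.\,1.1]{BBT23}, it is the composite of a dominant algebraic map $X_\CC\to Y$ and a closed immersion. A non-constant rational function on $Y$ gives a first integral.
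\end{proof}

We will also use the following density theorem.

\begin{theorem}[Esnault--Kerz \cite{EK23}]\label{ek}
The representations with quasi-unipotent local monodromy are Zariski dense in ${\rm Hom}(\Gamma,\GL_n(\CC))$.
\end{theorem}

\subsection{The $p$-adic Riemann--Hilbert functor}
In this subsection $X$ is a smooth variety over $K$.

\begin{theorem}[Liu--Zhu {\cite[Th.\,3.9]{LZ17}}, Diao--Lan--Liu--Zhu {\cite[Th.\,1.1, 1.7, 3.2.7, 3.2.12]{DLLZ}}]\label{rh}
There is a tensor functor $\LL\mapsto\Ddr(\LL)=(V,\nabla,G)$ from de Rham $\Q_p$-local systems on $X$ to algebraic vector bundles with a regular integrable connection and a Griffiths transverse filtration. It has the following properties.
\begin{enumerate}
\item It commutes with pullback, and over a point it is Fontaine's functor.
\item There is a functorial isomorphism $H^0_{\eet}(X_{\ol K},\LL)\otimes\bdr\simeq H^0_{\rm dR}(X,V)\otimes\bdr$.
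\item Suppose that $\LL$ has unipotent local monodromy. Then $V$ extends to a logarithmic connection $\ol V$ on $\ol X$ with nilpotent residues, and $G$ extends to a filtration by subbundles. The space of sections of $\gr_G\ol V$ killed by $\gr_G\nabla$ has the same dimension as $H^0_{\eet}(X_{\ol K},\LL)$.
\end{enumerate}
\end{theorem}

The last assertion is the logarithmic Hodge--Tate comparison in degree $0$. The extension in (3) is unique. Hence it commutes with tensor operations and with restriction to curves transverse to $D$.

Let $\LL$ be a de Rham $E$-local system, with $E\subset K$. Then $\Ddr(\LL)$ is a module over $E\otimes_{\Q_p}K$, and we set
$$D(\LL):=\Ddr(\LL)\otimes_{E\otimes_{\Q_p}K}K.$$
This is a direct summand of $\Ddr(\LL)$ as a filtered connection, and its rank is the $E$-rank of $\LL$. The functor $D$ is an $E$-linear tensor functor. By (2),
\begin{equation}\label{h0}
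\dim_EH^0_{\eet}(X_{\ol K},\LL)=\dim_KH^0_{\rm dR}(X,D(\LL)).
\end{equation}

We say that $\LL$ is \emph{geometrically irreducible} if $\LL\otimes_E\ol\Q_p$ is irreducible on $X_{\ol K}$.

\begin{theorem}[Petrov {\cite[Th.\,1]{Pet23}}]\label{pet}
A geometrically irreducible $\ol\Q_p$-local system on $X$ becomes de Rham after a twist by a character of ${\rm Gal}(\ol K/K)$.
\end{theorem}

\section{Comparison of two Hodge filtrations}\label{comparison}

\subsection{The Higgs field as a boundary map}
The following statement is in the spirit of geometric Sen theory. We derive it directly from the Poincar\'e Lemma.

\begin{proposition}\label{vanish}
Let $\sx$ be a smooth variety over $K\subset C$ and let $\LL$ be a de Rham local system on $\sx$. Write $\Ddr(\LL)=(V,\nabla,G)$ and $\theta=\gr_G\nabla$. Then, for every rigid analytic map $f:\A^1_C\to\sx_C^{\rm an}$, the map
$$f^*\theta:f^*\gr_GV\to f^*\gr_GV\otimes\Omega^1_{\A^1_C}$$
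is zero.
\end{proposition}

\begin{proof}
Let $\nu$ be the projection from the pro-\'etale site of $\sx^{\rm an}_{\CC_p}$ to its \'etale site. Let $\wh\so$ be the completed structure sheaf and let $\OC=\gr^0\so{\mathbb B}_{\rm dR}$. By \cite[Cor.\,6.13, Prop.\,6.16]{Sch13a}, the complex $\OC\otimes\Omega^\bullet(-\bullet)$ resolves $\wh\so$, and ${\rm R}\nu_*\OC=\so$.

Put $H^a=\gr^a_GV(-a)$ and $H=\bigoplus_aH^a$. The de Rham comparison isomorphism for $\LL$ induces on $\gr^0$ an isomorphism
$$\LL\otimes\OC\simeq H\otimes\OC$$
compatible with the Higgs fields.

For $a\leq b$, the sum $H^{[a,b]}=H^a\oplus\cdots\oplus H^b$ is a subquotient of the Higgs bundle $H$. By induction on $b-a$, the Higgs complex of $H^{[a,b]}\otimes\OC$ resolves a locally free $\wh\so$-module $M^{[a,b]}$. These modules are the subquotients of a filtration of $\LL\otimes\wh\so$ by subbundles. In particular we have exact sequences
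\begin{equation}\label{two}
0\to H^{a-1}\otimes\wh\so\to M^{[a-1,a]}\to H^a\otimes\wh\so\to0.
\end{equation}
Applying ${\rm R}\nu_*$ to the three resolutions gives the Higgs complexes of $H^{a-1}$, $H^{[a-1,a]}$ and $H^a$. So the boundary map
$$H^a\to H^{a-1}\otimes{\rm R}^1\nu_*\wh\so\simeq H^{a-1}\otimes\Omega^1(-1)$$
of \eqref{two} is $\theta$, up to sign.

Here ${\rm R}^1\nu_*\wh\so$ is identified with $\Omega^1(-1)$ by the Poincar\'e resolution. This identification is the Hodge--Tate isomorphism, by \cite[Sec.\,3.1.3]{EGN}. Up to a universal sign, the latter sends the Kummer class of a unit $u$ to $d\log u$ \cite[Lem.\,3.24]{Sch13b}. It therefore commutes with pullback along $\A^1_C\to\sx^{\rm an}_{\CC_p}$. Hence the boundary map of the pullback of \eqref{two} is $\pm f^*\theta$.

By Lemma~\ref{lift}, the pullback of $\LL\otimes\wh\so$ is a trivial bundle. A subbundle of a trivial $\wh\so$-bundle on $\A^1_C$ defines a map of diamonds to a Grassmannian. Such a map is rigid analytic \cite[Prop.\,10.2.3]{SW20}. So the pulled back filtration comes from a filtration by analytic subbundles. The pullback of \eqref{two} then splits locally in the analytic topology, and its boundary map is zero.
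\end{proof}

\subsection{Semistability}
For the rest of this section, $X$ is a smooth variety over $K$ with a good compactification $(\ol X,D)$ and a rational point $x$. We fix an ample class on $\ol X$. We replace $K$ by a finite extension whenever this is convenient.

\begin{lemma}\label{ss}
Let $\LL$ be a de Rham $\Q_p$-local system with unipotent local monodromy, and let $\ol V$ be as in Theorem~\ref{rh}(3). Then the logarithmic Higgs bundle $(H,\theta)=(\gr_G\ol V,\gr_G\nabla)$ is geometrically slope semistable of degree $0$.
\end{lemma}

\begin{proof}
The degree is $0$ because the residues of $\ol V$ are nilpotent. Suppose that $W\subset H$ is a saturated $\theta$-stable subsheaf of rank $r$ and positive degree. Let $\ol Y\subset\ol X$ be a general complete intersection curve and let $Y=\ol Y\cap X$. Then $N=\det W|_{\ol Y}$ is a line subbundle of positive degree of $\wedge^rH|_{\ol Y}$. The Higgs field kills $N$, since $\theta$ is nilpotent.

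Fix $y\in Y(K)$. For $m$ large, $N^{\otimes m}$ has a non-zero section vanishing at $y$. Set
$$\LL'=(\wedge^r\LL)^{\otimes m}|_Y,\qquad H'=(\wedge^rH)^{\otimes m}|_{\ol Y},$$
so that $H'$ is the Higgs bundle attached to $\LL'$. Let $P$ be the space of sections of $H'$ killed by the Higgs field. We have just shown that the evaluation map $P\to H'_y$ is not injective.

Now let $T=H^0_{\eet}(Y_{\ol K},\LL')$. This is a Galois subrepresentation of $\LL'_{\ol y}$, so it is de Rham. Its pullback to $Y$ is a sub-local system of $\LL'$. By functoriality we get maps
$$\gr\Ddr(T)\to P\to H'_y=\gr\Ddr(\LL'_{\ol y}).$$
The composite is injective, because Fontaine's functor is strictly exact on de Rham representations. The first two spaces have the same dimension by Theorem~\ref{rh}(3). So $P\to H'_y$ is injective, a contradiction.
\end{proof}

\subsection{The comparison theorem}
Fix an isomorphism $\ol K\simeq\CC$.

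\begin{theorem}\label{compare}
Assume that $H_1(X(\CC),\Z)$ is finite. Let $\LL$ and $\LL_1$ be geometrically irreducible de Rham $E$-local systems with unipotent local monodromy, where $E\subset K$. Put $V=D(\LL)_\CC$ and $V_1=D(\LL_1)_\CC$. Then:
\begin{enumerate}
\item The connection $V$ is irreducible and has unipotent local monodromy.
\item If $V\simeq V_1$ as connections, then $\LL\simeq\LL_1$ on $X_{\ol K}$.
\item If $V$ underlies a polarizable complex variation of Hodge structure, then its Hodge filtration $F$ equals the $p$-adic filtration $G$ up to a shift.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The local monodromy is unipotent by Theorem~\ref{rh}(3). Let $W\subset V$ be a non-zero subconnection of rank $r$. We may assume that it is defined over $K$. The regular connection $\det W$ has finite order, by the assumption on $H_1$. So, for some $m\geq1$, the line bundle $(\det W)^{\otimes m}$ is generated by a horizontal section $w$ of $D(\LL')$, where $\LL'=(\wedge^r_E\LL)^{\otimes m}$.

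Let $\LL'_0\subset\LL'$ be the sub-local system of geometric invariants. Applying \eqref{h0} to $\LL'_0$ and $\LL'$, we see that $w$ is a section of $D(\LL'_0)$. The isomorphism
$$\alpha:\LL_{\ol x}\otimes_E\bdr\simeq D(\LL)_x\otimes_K\bdr$$
is functorial and compatible with tensor products. Let $W'=\alpha^{-1}(W_x\otimes\bdr)$. Then the line $(\wedge^rW')^{\otimes m}$ lies in $\LL'_{0,\ol x}\otimes_E\bdr$.

Thus this line is fixed by $\pi_1^{\eet}(X_{\ol K},\ol x)$, acting $\bdr$-linearly. The line determines $W'$, so $W'$ is stable under this group. Since $\LL$ is geometrically irreducible, $W'$ is the whole space and $W=V$.

(2) By \eqref{h0} for $\LL^\vee\otimes_E\LL_1$, there is a non-zero map $\LL\to\LL_1$ on $X_{\ol K}$. It is an isomorphism by irreducibility.

(3) We follow a familiar uniqueness argument (cf.\ \cite{Sim10}). Both filtrations extend by subbundles to the Deligne extension $\ol V$. The Higgs bundle $\gr_F\ol V$ is stable of degree $0$, by (1) and Theorem~\ref{moc}. The Higgs bundle $\gr_G\ol V$ is a direct summand of degree $0$ of the one in Lemma~\ref{ss}, so it is semistable.

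Let $j$ be the largest integer such that $F^a\subset G^{a+j}$ for all $a$. The identity of $\ol V$ induces a map of Higgs bundles
$$\varphi:\bigoplus_a\gr^a_F\ol V\to\bigoplus_a\gr_G^{a+j}\ol V,$$
which is non-zero by the maximality of $j$. If $\varphi$ had a kernel, its image would have positive degree by stability of the source. This contradicts semistability of the target. So $\varphi$ is injective.

The total ranks agree, hence $\gr_F^a$ and $\gr_G^{a+j}$ have the same rank for all $a$. The inclusions of subbundles $F^a\subset G^{a+j}$ are therefore equalities.
\end{proof}

\section{The monodromy of an entire curve}\label{proof}

In this section $X$ is a smooth variety over $C$ and $f$ is a Zariski dense entire curve in $X$. We use the notation $k$, $X_\CC$, $\Gamma$, $\sr_n$ of Section~\ref{prelim}. We will prove:

\begin{theorem}\label{main2}
Every representation $\Gamma\to\GL_n(\CC)$ has finite image.
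\end{theorem}

\begin{remark}\label{covers}
By Lemma~\ref{lift}, everything proved below for $X$ also holds for its connected finite \'etale covers. They are defined over $\ol k$, so we keep the same isomorphism $\ol k\simeq\CC$.
\end{remark}

\subsection{Finiteness}

\begin{lemma}\label{finite}
\begin{enumerate}
\item The group $H_1(X_\CC(\CC),\Z)$ is finite.
\item For every $n$, the set $\sr_n$ is finite, and its members are integral.
\item Every member of $\sr_n$ underlies a polarizable complex variation of Hodge structure.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise the quasi-Albanese map of $X_\CC$ is non-constant. The invariant forms on its target pull back to logarithmic $1$-forms, and the common kernel of these forms has a first integral. This contradicts Lemmas~\ref{sym} and~\ref{first}.

(2) By Theorem~\ref{kz} and the same two lemmas, every semisimple representation $\Gamma\to\GL_n(\ol\Q)$ with unipotent local monodromy is bounded at all finite places. Since $\Gamma$ is finitely generated, it is integral.

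Let $M$ be the character variety over $\ol\Q$ of representations of rank $n$ with unipotent local monodromy. It is affine, and the trace functions separate its points. On $M(\ol\Q)$ they take values in the algebraic integers. A non-constant regular function on an irreducible variety omits only finitely many values. So the traces are constant on each irreducible component of $M$. Hence $M$ is finite and all its complex points are defined over $\ol\Q$.

(3) By Theorem~\ref{moc}(1), the group $\CC^\times$ acts on the finite set $\sr_n$. This group is divisible, so the action is trivial. We conclude by Theorem~\ref{moc}(2).
\end{proof}

\subsection{Counting local systems}

\begin{proposition}\label{key}
For every $V\in\sr_n$ we have $f^*\theta_V=0$.
\end{proposition}

Here $\theta_V$ is an algebraic Higgs field on $X_\CC$, which we base change to $C$.

\begin{proof}
Let $N$ be the cardinality of $\sr_n$.

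(i) \emph{Spreading out.} Write $k$ as the function field of a smooth variety $S$ over a finite extension $K$ of $\Q_p$. After shrinking $S$, the pair $(\ol X,D)$ spreads out to a smooth projective $S$-scheme with a relative strict normal crossings divisor. The complement $\sx\to S$ has a section. Put $\pi=\pi_1^{\eet}(X_{\ol k})=\wh\Gamma$. By \cite[Exp.\,XIII, Sec.\,4]{SGA1},
$$\pi_1^{\eet}(\sx)=\pi\rtimes\pi_1^{\eet}(S).$$
The fundamental group of any geometric fibre is identified with $\pi$, compatibly with the inertia groups at the boundary. We may replace $S$ by a connected finite \'etale cover, and $K$ by a finite extension, without changing $\ol k$.

(ii) \emph{Construction of $N$ de Rham local systems.} Fix an embedding $\ol\Q\subset\ol\Q_p$. By Lemma~\ref{finite}(2), the members of $\sr_n$ give continuous representations
$$\rho_1,\dots,\rho_N:\pi\to\GL_n(E)$$
for some $E$. They are absolutely irreducible and pairwise non-isomorphic, with unipotent local monodromy. Over $\ol\Q_p$ there are no others, as one sees by restricting to $\Gamma$ and using an isomorphism $\ol\Q_p\simeq\CC$.

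The group $\pi_1^{\eet}(S)$ therefore permutes their classes. The stabilizers are closed and of finite index, so after passing to a cover of $S$ every class is fixed. By Schur's lemma, the intertwiners for $\rho_i$ define a homomorphism $\pi_1^{\eet}(S)\to{\rm PGL}_n(E)$. It is continuous because $\rho_i(\pi)$ spans the matrix algebra. The map ${\rm SL}_n(E)\to{\rm PGL}_n(E)$ is a local isomorphism, so this homomorphism lifts to ${\rm SL}_n(E)$ on an open subgroup.

After a further cover of $S$, each $\rho_i$ thus extends to a geometrically irreducible local system $\LL_i$ on $\sx$. By Theorem~\ref{pet}, we may twist it by a Galois character and assume that it is de Rham. This does not change $\rho_i$. We enlarge $E$ and $K$ so that $E\subset K$.

Let $(V_i,\nabla,G)$ be the restriction of $D(\LL_i)$ to $X_{\ol k}=X_\CC$. The variety $X$ is a fibre of $\sx_C\to S_C$, so Proposition~\ref{vanish} gives
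\begin{equation}\label{zero}
f^*(\gr_G\nabla)=0\quad\text{on }f^*\gr_GV_i,\qquad 1\leq i\leq N.
\end{equation}

(iii) \emph{Passage to a closed fibre.} The family $\sx\to S$, its compactification and the filtered connections $D(\LL_i)$ are algebraic. They descend to a countable subfield $K_0\subset K$, with $S=S_0\otimes_{K_0}K$.

There is a closed point $s\in S$ lying over the generic point of $S_0$. Indeed, take a Noether normalization of an affine open subset of $S_0$, and a point above one whose coordinates in $K$ are algebraically independent over $K_0$.

The point $s$ embeds the countable field $K_0(S_0)$ in $\ol K$, and the generic point of $S$ embeds it in $\ol k$. Both targets are algebraically closed, of the cardinality of the continuum. So there is an isomorphism $\ol K\simeq\ol k=\CC$ compatible with the two embeddings. It identifies $\sx_s\otimes\ol K$ with $X_\CC$. By Theorem~\ref{rh}(1), it identifies $D(\LL_i|_{\sx_s})\otimes\ol K$ with $(V_i,\nabla,G)$.

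(iv) \emph{The count.} By (i), the local systems $\LL_i|_{\sx_s}$ are geometrically irreducible, have unipotent local monodromy, and are pairwise non-isomorphic over $\ol K$. By Lemma~\ref{finite}(1), we can apply Theorem~\ref{compare} to them.

Parts (1) and (2) show that $V_1,\dots,V_N$ are distinct members of $\sr_n$. Hence they are all of its members. By Lemma~\ref{finite}(3) and part (3) of the theorem, $G$ is the Hodge filtration of $V_i$ up to a shift. So $\gr_G\nabla=\theta_{V_i}$, and \eqref{zero} proves the proposition.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
We distinguish three cases, of increasing generality.

(i) \emph{Members of $\sr_n$.} Let $V\in\sr_n$. Its Galois conjugates also lie in $\sr_n$. By Proposition~\ref{key}, the derivative of $f$ lies in the kernel of every $\theta_{V^\sigma}$. If $V$ had infinite monodromy, Lemmas~\ref{finite}, \ref{period} and~\ref{first} would show that $f$ is degenerate. So $V$ has finite monodromy.

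(ii) \emph{Quasi-unipotent local monodromy.} Let $\rho$ be such a representation. The group $\rho(\Gamma)$ has a neat subgroup of finite index \cite[Th.\,6.11]{Rag72}. On the corresponding cover of $X$, the local monodromy of $\rho$ is unipotent. By (i) and Remark~\ref{covers}, its irreducible constituents there have finite image.

So $\rho(\Gamma_1)$ is unipotent for some subgroup $\Gamma_1\subset\Gamma$ of finite index. A non-trivial finitely generated unipotent group surjects onto $\Z$, whereas $\Gamma_1^{\rm ab}$ is finite by Lemma~\ref{finite}(1). Hence $\rho(\Gamma_1)$ is trivial and $\rho$ has finite image.

(iii) \emph{The general case.} By Jordan's theorem, every finite subgroup of $\GL_n(\CC)$ has an abelian subgroup of index at most some $J(n)$. Let $\Gamma_2$ be the intersection of all subgroups of $\Gamma$ of index at most $J(n)$. It has finite index, since $\Gamma$ is finitely generated.

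By (ii), every representation of rank $n$ with quasi-unipotent local monodromy has abelian image on $\Gamma_2$. This is a Zariski closed condition. By Theorem~\ref{ek}, it holds for all representations of rank $n$. Since $\Gamma_2^{\rm ab}$ is finite, they all have finite image.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $X'\to X$ be a projective resolution. The entire curve lifts to $X'$ by Lemma~\ref{lift}. Since $X$ is normal, $\pi_1^{\eet}(X')\to\pi_1^{\eet}(X)$ is surjective. So, for the first assertion, we may assume that $X$ is smooth. By Theorem~\ref{main2} and an isomorphism $\ol\Q_\ell\simeq\CC$, a continuous representation of $\wh\Gamma$ has finite image on the dense subgroup $\Gamma$. Hence it has finite image.

For the second assertion, the topological fundamental group of any complex model is finitely generated, with profinite completion $\pi_1^{\eet}(X)$. A finitely generated subgroup of $\GL_n(\CC)$ embeds in $\GL_n(\Z_\ell)$ for some $\ell$ \cite{Cas76}. So an infinite complex representation would give an infinite $\ell$-adic one. The converse follows by restriction, as above.
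\end{proof}

\section{Examples}\label{examples}

\subsection{Big and large representations}

\begin{proof}[Proof of Corollary~\ref{ggl}]
Let $Z$ be the Zariski closure of an entire curve. It is irreducible and has positive dimension. By Lemma~\ref{lift}, the curve lifts to a Zariski dense entire curve in a resolution of $Z$, hence in the normalization of $Z$. By Theorem~\ref{main}, the image of $\rho$ on the normalization is finite. Thus $Z\neq X$ in case (1), $Z\subset\Delta$ in case (2), and $Z$ cannot exist in case (3).
\end{proof}

The representation on the Tate module of an abelian variety is large, so we recover the first case of Theorem~\ref{old}. At the other extreme, a smooth variety with a big representation of semisimple Zariski closure is of log general type \cite{CDY}. For these varieties, Corollary~\ref{ggl}(2) is the strong Green--Griffiths--Lang statement for entire curves.

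The corollary also applies to a variety whose complex model carries a unitary local system with infinite monodromy. The Higgs field of such a local system is zero, so the degeneracy has to come from the other local systems used in the proof.

\subsection{Period maps}

\begin{corollary}\label{vhs}
Let $X_0$ be a smooth variety over a countable field $k_0$, given with embeddings in $C$ and in $\CC$. Suppose that $X_0\otimes\CC$ carries a polarizable complex variation of Hodge structure whose period map has discrete fibres. Then $X_0\otimes C$ contains no entire curve.
\end{corollary}

\begin{proof}
Let $Z$ be a resolution of the Zariski closure of an entire curve. The map $Z\to X_0\otimes C$ is defined over a countable field $k_1\supset k_0$. Extend the embedding $k_0\subset\CC$ to $k_1$. By Lemma~\ref{lift} and Theorem~\ref{main}, the pullback of the variation to the resulting complex model of $Z$ has finite monodromy. By the theorem of the fixed part, its period map is constant. This is impossible, since the image of $Z$ has positive dimension.
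\end{proof}

The variation need not be geometric or integral, and its monodromy need not be discrete. The corollary applies, at every prime, to all quotients of bounded symmetric domains by torsion-free arithmetic groups, including those of exceptional type.

\subsection{Other sources}

\begin{remark}\label{gm}
Theorem~\ref{main} fails for analytic maps from ${\mathbb G}_m$, as the uniformization of a Tate curve shows. For projective $X$, the conjecture of Morrow--Rosso \cite{MR} predicts a virtually abelian fundamental group in that case. We have not proved this, even for linear quotients. On ${\mathbb G}_m$, a symmetric differential may pull back to a non-zero multiple of $(dz/z)^m$ and a local system may have Kummer monodromy, so Lemma~\ref{sym} and Proposition~\ref{vanish} no longer apply. We also say nothing about non-linear quotients of the fundamental group.
\end{remark}

\end{document}
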